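\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\mt}{m^{\mathrm t}}
\newcommand{\mo}{m^{\mathrm o}}
\newcommand{\one}{\mathbf 1}

\title{Generic global regularity and controllability of the three-dimensional
Navier--Stokes equations by one localized impulse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the unforced incompressible Navier--Stokes equations in $\R^3$. The
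only control is one impulse at time zero, which changes the initial vorticity
inside a given, arbitrarily small ball. We prove that for an open and dense set
of initial velocities in $L^2\cap L^4$ the impulse can be chosen so that the
solution is smooth for all positive times. For a residual set of initial
velocities it can be chosen so that the solution comes arbitrarily close to any
prescribed state in arbitrarily short time. No smallness or symmetry is assumed.
The proof rests on large exact solutions which die out almost instantly and yet
move the surrounding fluid by a fixed amount. We build them from a lacunary sum
of swirling spherical layers, by a convergent expansion in a frame that follows
the layers.
\end{abstract}

\noindent\emph{Keywords:} Navier--Stokes equations; starting control; impulsive
control; global regularity; approximate controllability; potential flows.

\tableofcontents

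\section{Introduction}

We begin with the control system, the class of solutions and the statement of
the theorem.

\subsection{The mathematical model}

A viscous incompressible fluid fills $\R^3$. Its velocity $u$ and pressure $\pi$
satisfy
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla\pi-\Delta u=0,\qquad \div u=0 .
\end{equation}
Let $Q=\nabla\Delta^{-1}\div$, and let $P=I-Q$ be the Leray projector. Given an
open ball $B_c$ and a velocity $u_0$, we take the initial condition
\begin{equation}\label{IC}
u(0)=u_0+Pg,\qquad g\in C_c^\infty(B_c;\R^3).
\end{equation}
This is the effect of the impulsive force $\delta_0(t)g(x)$. The vorticity is
changed by $\curl g$, hence only inside $B_c$, and the fluid is left alone
afterwards. One calls $g$ a \emph{starting control}.

\subsection{Definition of strong solutions}

Let $\cH$ be the Banach space of divergence-free fields in $L^2\cap L^4(\R^3)$.

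\begin{definition}
A strong solution on $[0,T]$ is a field $u\in C([0,T];\cH)$ which satisfies
\eqref{NS} against all divergence-free test fields. We write $u(t)=S(t)u(0)$.
\end{definition}

We use the following classical facts \cite{FJR,Kato}. Strong solutions are
unique, are smooth for $t>0$, and satisfy Duhamel's formula and the energy
identity. On a bounded set of $\cH$ they exist, and are uniformly bounded, on a
common time interval. The map $S(t)$ is defined on an open subset of $\cH$ and is
continuous there. If $u(0)\in\cH$ is small in $L^3$, the solution is global.

\subsection{Main result}

\begin{theorem}\label{main}
\begin{itemize}
\item[(i)] Let $B_c$ be any open ball. The set of $u_0\in\cH$ for which there is
$g\in C_c^\infty(B_c;\R^3)$ such that \eqref{NS}, \eqref{IC} has a global strong
solution is open and dense in $\cH$.
\item[(ii)] There is a dense $G_\delta$ subset of $\cH$ whose elements $u_0$ have
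the following property. For every open ball $B_c$, every $u_1\in\cH$ and all
$T,\nu>0$, there are $g\in C_c^\infty(B_c;\R^3)$ and $\tau\in(0,T)$ such that
\eqref{NS}, \eqref{IC} has a strong solution on $[0,\tau]$ with
$\|u(\tau)-u_1\|_{\cH}<\nu$.
\end{itemize}
\end{theorem}

In particular, no blow-up criterion that is stable in $\cH$ can involve only the
initial vorticity outside a ball. The theorem is a statement about generic data:
we do not prove it for every $u_0$.

\medskip\noindent\textbf{References.}
As a control counterpart of the regularity problem, Fursikov proposed to
stabilize large data of the periodic three-dimensional system, within the class
of strong solutions, by impulses supported in a fixed subdomain; see
\cite[Section 1]{FO}. In \cite{FS,FO} it is proved that one starting control on
the vorticity suffices for the normal parabolic equation. That is an explicitly
solvable model, in which only the component of the nonlinearity collinear in
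$L^2$ to the vorticity is kept. To our knowledge no result of this kind was
available for \eqref{NS} itself, even for a dense set of data.

With controls acting during a time interval, global controllability goes back to
Coron \cite{Coron} and Fursikov and Imanuvilov \cite{FI}. See \cite{CMS} for
Navier boundary conditions, and the recent work of Huang, Liu and Zhuo \cite{HLZ}
for no-slip walls. These proofs create a very large auxiliary flow, and use the
force to keep it regular and to remove it at the end. Neither is possible with a
starting control, and this is the difficulty we have to overcome. When the whole
initial datum is free, density of the reachable set at a fixed time is the
Bardos--Tartar problem, for which we refer to \cite{BLT} in dimension two. Large
perturbations that preserve global regularity are constructed in \cite{CGZ}.
They are not localized, and the unperturbed solution is assumed to be global.

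Several of our tools have antecedents. Quadratic effects of short and strong
controls were used to move an immersed solid at a distance in \cite{GKS,Kol}.
Generating a transport by Lie brackets of potential flows, with a density proof
based on the Kelvin transform, appears in \cite{HLZ}; Lemma~\ref{brackets} is an
explicit whole-space version. Permutations of cubes by incompressible flows go
back to \cite{Shn}. Lacunary sums whose quadratic effects accumulate are used in
\cite{BP,Yoneda}. Analyticity compensates a loss of derivatives in some
directions in \cite{SC,CGP}. The representation of the velocity modulo gradients
is that of \cite{Ose}.

\medskip\noindent\textbf{Generalizations and open problems.}
The main remaining question is whether Theorem~\ref{main} holds for every $u_0$.
Section~\ref{concl} explains where genericity enters. Our proof uses the exact
rotational symmetry of $\R^3$, so it does not cover the torus, which is the
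setting of \cite{FS,FO}. We also do not prove that $g$ can be taken
divergence-free, nor that $\tau$ can be prescribed in (ii).

\paragraph{Plan of the paper}
Section~\ref{prel} reduces Theorem~\ref{main} to the construction of one
elementary displacement, Theorem~\ref{engine}. Section~\ref{frame} rewrites
\eqref{NS} in a moving frame, and Section~\ref{linear} contains the linear
estimates. In Section~\ref{series} we solve the system by a power series. In
Section~\ref{ends} we identify its initial and final states and prove
Theorem~\ref{engine}. Section~\ref{concl} reviews the construction. Two
independent lemmas are proved in the appendices.

\section{Preliminary reductions}\label{prel}

Here we deduce Theorem~\ref{main} from a statement on transport, and that
statement from a single special case. We put the centre of $B_c$ at the origin
and write $B_r=\{|x|<r\}$. The norm of $C^1_b$ is the supremum of a map and of its
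first derivatives.

\begin{definition}
Let $O$ be a ball and $a,a'\in\cH$. We write $a\leadsto_Oa'$ if there are
$a_k\to a$ in $\cH$, fields $g_k\in L^4$ vanishing outside $O$, and times
$0\le\tau_k\to0$, such that $S(\tau_k)(a_k+Pg_k)$ is defined and tends to $a'$ in
$\cH$.
\end{definition}

This relation is closed in $\cH\times\cH$. It is not affected by adding $Pg$ to
$a$, if $g\in L^4$ vanishes outside $O$.

Let $\mathcal D$ be the group of $C^1$ diffeomorphisms $\Theta$ of $\R^3$ such that
$\Theta-\id$, $D\Theta$ and $(D\Theta)^{-1}$ are bounded. We set
\[
\Theta^*h=(D\Theta)^T(h\circ\Theta),\qquad \Theta^\sharp=P\Theta^* .
\]
These operators are bounded on $L^2\cap L^4$. Since $\Theta^*$ preserves
gradients, $\Theta^\sharp P=\Theta^\sharp$ and
$(\Phi\circ\Theta)^\sharp=\Theta^\sharp\Phi^\sharp$.

\begin{definition}
A map $\Theta\in\mathcal D$ is realizable from $O$ if $\Theta^\sharp a\leadsto_Oa$
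for all $a\in\cH$.
\end{definition}

In other words, an impulse in $O$ transports the vorticity lying outside $O$ by
$\Theta$, and leaves any desired vorticity in $\Theta(O)$. The identity is
realizable. It is always enough to check the definition for a dense set of $a$.

\subsection{A reduction of Theorem~\ref{main} to a transport property}

\begin{theorem}\label{transport}
Let $A\in C_c^\infty([0,1]\times(\R^3\setminus\{0\});\R^3)$. The time-one map of the
flow of $\curl A$ is realizable from $B_c$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main} from Theorem~\ref{transport}]
Fix $B_c,u_1,T,\nu$, and let $\mathcal O$ be the set of $u_0$ for which the
conclusion of (ii) holds. It is open. We prove that it is dense. We may assume
$u_1=Pb$, and we only have to approximate $Pa$ by elements of $\mathcal O$, where
$a,b\in C_c^\infty(\R^3;\R^3)$.

\emph{Step 1: spreading the control zone.}
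Choose $\mathcal Q=[-h,h]^3$ with $3\mathcal Q\subset B_c$, and integers $M>n\ge3$
such that $a,b$ are supported in $n\mathcal Q$. Cut $n\mathcal Q$ into cubic blocks
of side $h/k$, and each block into $M^3$ equal cubic cells. Mark one cell in each
block, and let $D_k$ be the union of the marked cells. Then
$M^3\one_{D_k}\rightharpoonup\one_{n\mathcal Q}$ as $k\to\infty$, and
$|D_k|=(n/M)^3|\mathcal Q|<|\mathcal Q|$. We can therefore pair the marked cells
outside $3\mathcal Q$ with distinct unmarked cells in
$3\mathcal Q\setminus\mathcal Q$. Let $D_k'$ be the union of all paired cells, so
that $|D'_k|\le2|D_k|$. We claim that
\begin{equation}\label{claim}
P\big((1-\one_{D'_k})a\big)\leadsto_{B_c}Pb_k,\qquad
b_k:=(1-\one_{D_k'})a+M^3\one_{D_k}(b-a).
\end{equation}

Shrink each cell about its centre by a factor $\theta<1$, and let $C_\theta$ be the
union of the resulting closed cubes. The cubes outside $\mathcal Q$ can be moved
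by translations, staying disjoint from each other and from $\mathcal Q$, so that
paired cubes are exchanged and the others return to their places. Indeed, the
space of configurations of finitely many distinct points of $\R^3\setminus\{0\}$ is
path-connected. So we dilate the set of centres by a large factor, follow a
dilated path of configurations, and contract again.

This motion is induced by a field $\curl A$ as in Theorem~\ref{transport},
vanishing on $\mathcal Q$: near a cube with centre $c(s)$ take
$A=\frac12c'(s)\times(x-c(s))$, and cut off. Its time-one map satisfies
\[
\Theta^*(\one_{C_\theta}b_k)=\one_{C_\theta}(1-\one_{D'_k})a\quad\text{outside }3\mathcal Q .
\]
We apply Theorem~\ref{transport} and let $\theta\to1$ to obtain \eqref{claim}.

\emph{Step 2: viscosity removes the oscillations.}
Along a subsequence $\one_{D'_k}a\rightharpoonup e$, so that
$b_k\rightharpoonup b-e$. The fields $\one_{D'_k}a$ and $e$ are $O(M^{-3/4})$ in
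$L^2\cap L^4$. Fix $M$ large. The $b_k$ are uniformly bounded and have a common
compact support. Hence the solutions with data $Pb_k$ and $P(b-e)$ are uniformly
bounded in $\cH$ on some interval $[0,\tau]$, and
$e^{t\Delta}P(b_k-b+e)\to0$ in $\cH$ for each $t>0$. We take $\tau<\min(1,T/2)$ so
small that $S(\tau)P(b-e)$ is close to $P(b-e)$.

Let $\phi(t)=\limsup_k\|S(t)Pb_k-S(t)P(b-e)\|_\cH$. The operator
$e^{t\Delta}P\div$ has norm $O(t^{-7/8})$ from $L^2$ to $\cH$. Duhamel's formula and
Fatou's lemma give
\[
\phi(t)\le C\int_0^t(t-s)^{-7/8}\phi(s)\,ds,\qquad 0<t\le\tau,
\]
and so $\phi(\tau)=0$. Thus $\|S(\tau)Pb_k-u_1\|_\cH<\nu$ for some $k$. By
\eqref{claim}, the continuity of $S$ and the density of $C_c^\infty(B_c)$ in
$L^4(B_c)$, the field $P((1-\one_{D_k'})a)$ lies in the closure of $\mathcal O$.
Letting $M\to\infty$, so does $Pa$.

\emph{Step 3: conclusion.}
Baire's theorem, applied to countably many choices of $(B_c,u_1,T,\nu)$, gives
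(ii). Taking $u_1=0$ and $\nu$ small gives the density in (i). By the energy
identity, a global strong solution is small in $L^3$ at some time. Hence the data
of global solutions form an open set, which gives the openness in (i).
\end{proof}

\subsection{Proving Theorem~\ref{transport} from one elementary displacement}

\begin{theorem}\label{engine}
There are $s_0,C>0$ such that for each $s\in(0,s_0)$ there is $\Phi_s\in\mathcal D$,
realizable from $B_7$, with
\[
\big\|\Phi_s-\id+s\nabla\partial_3^2|x|^{-1}\big\|_{C^1_b(\R^3\setminus B_7)}\le Cs^{3/2}.
\]
\end{theorem}

We also need the following lemma, proved in Appendix~\ref{appA}.

\begin{lemma}\label{brackets}
Let $\mathcal Y$ be the span of the fields $\nabla\partial^\beta|x|^{-1}$,
$|\beta|\ge2$. For $r>0$ and $A\in C_c^\infty(\R^3;\R^3)$, the field $\curl A$ is a
limit in $C^1_b(\R^3\setminus B_r)$ of linear combinations of Lie brackets $[X,Y]$
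with $X,Y\in\mathcal Y$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{transport} from Theorem~\ref{engine}]
Choose $r$ such that $B_{2r}\subset B_c$ and $A=0$ on $B_{2r}$. Set
$K=\R^3\setminus B_c$ and $E=\R^3\setminus B_r$. Unless another ball is named,
realizable means realizable from $B_c$. We use two rules.

(R1) \emph{If $\Theta$ is realizable, $\Theta(K)\subset E$, and $\Phi$ is realizable
from $B_r$, then $\Phi\circ\Theta$ is realizable.}
Let $c_k=a_k+Pg_k$ and $\tau_k$ witness $\Phi^\sharp a\leadsto_{B_r}a$. We have
$\Theta^\sharp c_k\leadsto_{B_c}c_k$, and $\Theta^*g_k$ vanishes on $K$. Hence
$\Theta^\sharp a_k\leadsto_{B_c}c_k$. Since $S(\tau_k)$ is continuous at $c_k$, a
diagonal choice gives $\Theta^\sharp\Phi^\sharp a\leadsto_{B_c}a$.

(R2) \emph{If the $\Theta_k$ are realizable, $\Theta\in\mathcal D$, and
$\Theta_k-\Theta\to0$ in $C^1_b(K)$, then $\Theta$ is realizable.}
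Indeed, $\one_K\Theta_k^*b\to\one_K\Theta^*b$ in $L^2\cap L^4$ for $b\in C_c^\infty$.

Let $X$ be a smooth field, bounded with all its derivatives. Call it
\emph{attainable} if $e^{TX}\circ\Theta$ is realizable whenever $\Theta$ is
realizable and the sets $e^{sX}\Theta(K)$, $0\le s\le T$, stay at a positive distance
from $B_r$. By (R2), this depends only on $X|_E$ and passes to limits in
$C^1_b(E)$.

Suppose that $\Phi_s=\id+sX+o(s)$ in $C^1_b(E)$. By the convergence of Euler's
scheme for the flow and for its linearization,
$(\Phi_{T/k})^k\circ\Theta-e^{TX}\circ\Theta\to0$ in $C^1_b(K)$, and the intermediate
images of $K$ stay at a positive distance from $B_r$. Apply this to
\[
e^{sX}e^{sY}\qquad\text{and}\qquad e^{-\sqrt sY}e^{-\sqrt sX}e^{\sqrt sY}e^{\sqrt sX}.
\]
It follows that the attainable fields form a convex cone, which contains $[X,Y]$
whenever it contains $\pm X$ and $\pm Y$.

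Now apply it to the maps of Theorem~\ref{engine}, after a scaling, a rotation and
a translation. By (R1) and (R2), the fields $-\nabla(e\cdot\nabla)^2|x-x_0|^{-1}$ on
$E$ are attainable for $|e|=1$ and $|x_0|<r/2$. Their sum over an orthonormal basis
of vectors $e$ is zero, so their opposites are attainable too. Polarization in $e$
and difference quotients in $x_0$ give all of $\mathcal Y$. By
Lemma~\ref{brackets}, each $\curl A(s,\cdot)$ is attainable.

The flows of these fields fix $B_{2r}$, so they keep $K$ outside $B_{2r}$. We
approximate $A$ by fields that are piecewise constant in time and conclude by (R2).
\end{proof}

\subsection{Strategy for Theorem~\ref{engine}}

The following count motivates the construction. A swirl along spheres, with
radial wave number $\lambda$ and speed $\eps\lambda^2$, lasts for a time
$\lambda^{-2}$. In that time its centrifugal force can stop a large-scale flow of
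speed $\eps^2\lambda^2$, which meanwhile moves the fluid by $\eps^2$. We superpose
$L=\eps^{-2}$ dyadic values of $\lambda$ and let $L\to\infty$. The total displacement
is of order one, while the duration tends to zero.

The Reynolds numbers tend to infinity. However, in a frame following the layers,
the instabilities only cost derivatives along spheres. The azimuthal derivative
comes with a factor $\eps$, and the others with a factor $\eps^2$, which is summable
over the $L$ scales.

\section{Reformulation in a moving frame}\label{frame}

This section turns \eqref{NS} into a system in which that structure is visible.
Let $\Sigma=\{1\le|y|\le2\}$. Fix a radial $\chi\in C_c^\infty(\{\frac12<|y|<3\})$,
equal to $1$ for $\frac34\le|y|\le\frac94$, and set
\[
Z=\chi\,e_3\times y,\qquad \Omega=y\times\nabla,\qquad\text{so that}\quad Z\cdot\nabla=\chi\Omega_3 .
\]
Fix $b\in C_c^\infty(\R^3;\R^3)$ and $\eps>0$. The unknowns are a diffeomorphism
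$x=\Psi(t,y)$, a scalar $f$ and a vector field $m$. We write $F=D\Psi=I+G$ and
$J=\det F$.

All fields are regarded as functions of $(t,y)$, with Cartesian components, and
$\partial_t$ is taken at fixed $y$. Operators in the variable $x$ carry a subscript;
thus $\nabla_x=F^{-T}\nabla$. Changing variables in the Laplace equation gives, for
small $G$,
\begin{equation}\label{Qx}
Q_xh=F^{-T}\sum_{i\ge0}\big(Q\,(I-JF^{-1}F^{-T})\big)^iQ(JF^{-1}h).
\end{equation}

The vector $F^{-T}y$ is normal to the images of the spheres. We split
$m=n+\mt+\mo$ into a normal, a tangential and an outer part:
\[
n=\sigma F^{-T}y,\quad \sigma=\chi\,\frac{m\cdot F^{-T}y}{|F^{-T}y|^2},\qquad
\mt=\chi m-n,\qquad \mo=(1-\chi)m .
\]
We further set
\[
\tilde Z=FZ,\quad p=F^{-T}b,\quad w=\eps f\tilde Z+\mt,\quad v=P_xn-Q_xw,\quad U=P_x(\mo+p),
\]
and look for the velocity in the form
\begin{equation}\label{ansatz}
u=P_x(\eps f\tilde Z+m+p)=w+v+U .
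\end{equation}

\begin{proposition}\label{reform}
Suppose that
\begin{equation}\label{sys}
\partial_t\Psi=v,\qquad (\partial_t-\Delta)f=\mathcal T^f+\mathcal V^f,\qquad
(\partial_t-\Delta)m=\mathcal T^m+\mathcal V^m+\mathcal R_1+\mathcal R_2,
\end{equation}
where $\mathcal T^f=-w\cdot\nabla_xf$, $\mathcal V^f=(\Delta_x-\Delta)f$,
$\mathcal V^m=(\Delta_x-\Delta)m$, and
\begin{align*}
\mathcal T^m&=-2\eps f\,\tilde Z\cdot\nabla_xv-\eps f\,w\cdot\nabla_x\tilde Z-w\cdot\nabla_x\mt
-\mt\cdot\nabla_xv-(D_xv)^T(m-\mt),\\
\mathcal R_1&=\eps\big(2\nabla_xf\cdot\nabla_x\tilde Z+f\Delta_x\tilde Z\big),\\
\mathcal R_2&=U\times\curl_x(\eps f\tilde Z+m+p)+w\times\curl_x(\mo+p)-\curl_x\curl_xp .
\end{align*}
Then \eqref{ansatz}, as a function of $(t,x)$, solves \eqref{NS}.
\end{proposition}

\begin{proof}
Write $\equiv$ for equality modulo $x$-gradients, and let
$M=\eps f\tilde Z+m=w+n+\mo$. For any field $h$,
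\[
\partial_t|_x\,h+\curl_xh\times v\equiv\partial_th+(D_xv)^Th .
\]
The right-hand side vanishes for $h=p$, because $\partial_tF=(D_xv)F$. Next,
\[
\curl_xn=\curl_xv,\qquad \curl_xw\times w\equiv w\cdot\nabla_xw,\qquad
\curl_xv\times w=w\cdot\nabla_xv-(D_xv)^Tw .
\]
Hence \eqref{NS}, in the form
$(\partial_t|_x-\Delta_x)(M+p)+\curl_x(M+p)\times u\equiv0$, reads
\[
\partial_tM-\Delta_xM+w\cdot\nabla_x(w+v)+(D_xv)^T(m-\mt)\equiv\mathcal R_2 .
\]
Since $\partial_t\tilde Z=\tilde Z\cdot\nabla_xv$, this is the equation for $m$ plus
$\eps\tilde Z$ times the equation for $f$.
\end{proof}

Three features of the system will be used. First, $w$ only differentiates along
spheres:
\begin{equation}\label{tang}
\tilde Z\cdot\nabla_x=Z\cdot\nabla,\qquad \mt\cdot\nabla_x=A\cdot\Omega,\qquad
A:=|y|^{-2}\,y\times F^{-1}\mt .
\end{equation}
Secondly, the whole gradient of $v$ is given by such derivatives. The formulas
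$\div_x(Fh)=J^{-1}\div(Jh)$ and $\curl_x(F^{-T}h)=J^{-1}F\curl h$ yield
\begin{equation}\label{divcurl}
\div_xv=-J^{-1}\big(\eps\chi\,\Omega_3(Jf)+\Omega\cdot(JA)\big),\qquad
\curl_xv=-J^{-1}F\,\Omega\sigma .
\end{equation}
The entries of $D_xv$ are obtained from these quantities by the operators
$\partial_{x_i}\partial_{x_l}\Delta_x^{-1}$, which are the entries of $Q_x$. We set
\[
\Gamma=t\,Dv=t\,(D_xv)F,\qquad\text{so that}\quad t\,\partial_tG=\Gamma .
\]
Thirdly, if $K$ is a Jacobian matrix, such as $F$, $\Gamma$ or $D\tilde Z$, then
\begin{equation}\label{jac}
D(KZ)=(Z\cdot\nabla)K+K\,DZ .
\end{equation}
Thus any derivative of $KZ$ costs only an azimuthal derivative of $K$.

\section{Linear estimates}\label{linear}

We now introduce the norms, and right inverses of $\partial_t-\Delta$ and
$\partial_t$. For a large integer $L$ we put
\[
\eps=L^{-1/2},\qquad t_2=4^{-L},\qquad t_1=t_2^2,\qquad t_0=t_2^3 .
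\]
The solution will be defined on $[t_0,t_2]$. Constants denoted by $C$ do not depend
on $L$, $t$ or $b$.

\subsection{Function spaces}

With $\ell^2=t+\operatorname{dist}(y,\Sigma)^2$ and $\langle y\rangle^2=1+|y|^2$, define
the weight
\[
\rho(t,y)=\frac1t\Big(\frac t{\ell^2}\Big)^{15/16}\Big(1+\frac{\ell^2}{t_1}\Big)^{-2}
+t_2^{1/4}\Big(\frac{t_2}t\Big)^{1/16}\langle y\rangle^{-2}.
\]
Directly from this formula, for $t_0\le\tau\le t\le t_2$,
\begin{gather}
\rho(t,y')\le C\Big(1+\frac{|y-y'|}{\sqrt t}\Big)^6\rho(t,y),\qquad
\Big(\frac t\tau\Big)^{1/16}\le\frac{\rho(\tau,y)}{\rho(t,y)}\le\Big(\frac t\tau\Big)^3,\label{w1}\\
t\rho\le C\langle y\rangle^{-2},\qquad
\rho(t,y)\le Ct_2^{1/8}\langle y\rangle^{-2}\quad\text{if }\chi(y)\ne1\text{ or }t=t_2 .\label{w2}
\end{gather}
For $r\in\{0,2\}$ we use H\"older norms at the scale $\sqrt t$, with half a
derivative in the rotations $R\in SO(3)$:
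\[
|h|_{r,t,\rho}=\sup_y\frac{\|h(y+\sqrt t\,\cdot)\|_{C^{r,1/2}(B_1)}}{\rho(t,y)},\qquad
\|h\|_{r,t,\rho}=|h|_{r,t,\rho}+\sup_{R\ne I}\frac{|h\circ R-h|_{r,t,\rho}}{|R-I|^{1/2}} .
\]
The same notation is used with the weight $1$. With $\hat y=y/|y|$ and
$\varpi(r)=\min(r^{1/2},r^{-2})$, let
\[
\|h\|_*=\sup_y\langle y\rangle^2|h(y)|+\sup_{0<|y|\le1}\frac{|h(y)-h(0)|}{|y|^{1/2}}
+\sup_{|y|=|y'|,\ y\ne y'}\frac{|h(y)-h(y')|}{\varpi(|y|)\,|\hat y-\hat y'|^{1/2}} .
\]
The space $\cM^r=\cM^r_t$ has norm $\|\cdot\|_{r,t,\rho}$, and $\cX=\cX_t$ has norm
$\|\cdot\|_{2,t,1}+\|\cdot\|_*$. All these norms are rotation invariant. A function of
time is measured at time $t$ in the norm with index $t$.

\begin{lemma}\label{spaces}
The following bounds hold, for $0\le i\le2$.
\begin{itemize}
\item[(i)] $\|hh'\|_\cX\le C\|h\|_\cX\|h'\|_\cX$ and
$\|hg\|_{\cM^2}\le C\|h\|_\cX\|g\|_{\cM^2}$.
\item[(ii)] $t^{i/2}\|g\nabla^ih\|_{\cM^0}\le C\|h\|_\cX\|g\|_{\cM^0}$ and
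$t^{i/2}\|\nabla^ig\|_{\cM^0}\le C\|g\|_{\cM^2}$.
\item[(iii)] $t\|g\|_\cX+t^{1/4}\|(1-\chi)g\|_\cX\le C\|g\|_{\cM^2}$.
\item[(iv)] $\|Qh\|_\cX\le C\|h\|_\cX$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from Leibniz' rule. Part (iii) follows from \eqref{w2};
on $B_{1/2}$ we use $|g(y)-g(y')|\le Ct^{-1/4}|y-y'|^{1/2}\|g\|_{\cM^2}$. Part (iv) is
proved in Appendix~\ref{appB}.
\end{proof}

\subsection{Solving the heat equation partly backwards}

Fix $\psi\in C_c^\infty(\R)$ equal to $1$ near $0$. For $0<\Lambda\le6$ we define
\begin{equation}\label{mixed}
\widehat{\mathcal S_\Lambda g}(t,\xi)=\int_{t_0}^{t_2}e^{-(t-\tau)|\xi|^2}
\big(\one_{\tau<t}-\psi(\tau|\xi|^2)\big)\hat g(\tau,\xi)\,d\tau ,
\end{equation}
together with $\mathcal I_\Lambda g=-\int_t^{t_2}g\,d\tau$ and
$E_\Lambda(t)=(t_2/t)^\Lambda$. Formula \eqref{mixed} chooses the initial datum so as to
cancel the long-lived part of the response to $g$. This is where the control enters.
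For $\Lambda>6$ we solve forwards:
\[
\mathcal S_\Lambda g=\int_{t_0}^te^{(t-\tau)\Delta}g\,d\tau,\qquad
\mathcal I_\Lambda g=\int_{t_0}^tg\,d\tau,\qquad E_\Lambda(t)=(t_2t/t_0^2)^\Lambda .
\]
In both cases $(\partial_t-\Delta)\mathcal S_\Lambda g=\partial_t\mathcal I_\Lambda g=g$, and
\begin{equation}\label{E}
E_\Lambda E_{\Lambda'}\le E_{\Lambda+\Lambda'},\qquad 1\le E_\Lambda\le256^{L\Lambda}.
\end{equation}

\begin{lemma}\label{heat}
With $C$ independent of $\Lambda$, the following holds on $[t_0,t_2]$.
\begin{itemize}
\item[(i)] If $t\|g_0\|_{\cM^0}\le E_\Lambda$ and $t\|g_2\|_{\cM^2}\le(1+\Lambda)E_\Lambda$,
then $\|\mathcal S_\Lambda(g_0+g_2)\|_{\cM^2}\le CE_\Lambda$.
\item[(ii)] If $t\|g\|_\cX\le\Lambda E_\Lambda$, then $\|\mathcal I_\Lambda g\|_\cX\le CE_\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\tau\le t$ we have
$C^{-1}\|h\|_{\cX_\tau}\le\|h\|_{\cX_t}\le C(t/\tau)^{5/4}\|h\|_{\cX_\tau}$, and (ii) follows
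by integration.

Since $\mathcal S_\Lambda$ commutes with rotations, it suffices to prove (i) for the
norms $|\cdot|_{r,t,\rho}$. We use the Schauder estimate for sources that are bounded in
time and H\"older in space: with $t'=\max(t_0,t/2)$,
\begin{equation}\label{schauder}
\Big|\int_{t'}^te^{(t-\tau)\Delta}g\,d\tau\Big|_{2,t,\rho}\le C\sup_{t'\le\tau\le t}\tau|g(\tau)|_{0,\tau,\rho}.
\end{equation}
The weighted form follows from the usual one by a partition of unity at the scale
$\sqrt t$, the Gaussian decay of the kernel and \eqref{w1}.

Let $\Lambda\le6$. Then $g_2$ can be absorbed in $g_0$. For $\tau>t$, the multiplier in
\eqref{mixed} is a function of $\sqrt\tau\,\xi$ that stays bounded in the Schwartz
class. By \eqref{w1}, these times contribute at most
$CE_\Lambda(t)\int_t^\infty(t/\tau)^{1/16}\,d\tau/\tau$. For $\tau<t/2$, the multiplier is a
function of $\sqrt t\,\xi$ which is $O((\tau/t)^{10})$ in the Schwartz class, while
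$(\rho E_\Lambda)(\tau)\le(t/\tau)^9(\rho E_\Lambda)(t)$. For $t/2<\tau<t$, it is the heat
multiplier minus a bounded family of Schwartz functions of $\sqrt t\,\xi$, and
\eqref{schauder} applies.

Let $\Lambda>6$, so that $E_\Lambda(\tau)=(\tau/t)^\Lambda E_\Lambda(t)$. For $g_0$ we use
\eqref{schauder} and, when $\tau<t/2$, the smoothing of the heat kernel and \eqref{w1}.
For $g_2$ we use $|e^{(t-\tau)\Delta}h|_{2,t,\rho}\le C(t/\tau)^5|h|_{2,\tau,\rho}$ and
$(1+\Lambda)\int_0^t(\tau/t)^{\Lambda-5}\,d\tau/\tau\le7$.
\end{proof}

\section{The expansion}\label{series}

In this section we solve \eqref{sys} by a power series in the amplitudes of the swirl
and of $b$.

\subsection{Definition of the coefficients}

We assume from now on that the components of $b$ contain only finitely many spherical
harmonics. The corresponding fields $Pb$ are dense in $\cH$. Fix $N\ge1$ such that,
along rotations $R$ about any axis through the origin, $R^{-1}b\circ R$ is a
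trigonometric polynomial of degree at most $N$ in the angle. We take $L\ge N^2$.

Let $\chi_0\not\equiv0$ be smooth, radial and supported in $\Sigma$. Let
$\gamma\in(0,1)$ be a small constant, on which the constants $C$ of this section do not
depend. The main profile is
\begin{equation}\label{profile}
f^\circ(t,y)=\gamma^2\chi_0(y)\sum_{2L<i\le3L}4^ie^{-4^it}\cos(2^i|y|).
\end{equation}
We have $\sum_{2L<i\le3L}4^ie^{-4^it}(1+2^i\sqrt t)^3\le Ct^{-1}e^{-t/t_1}\le C\rho$ on
$\Sigma$. In $(\partial_t-\Delta)f^\circ$ the terms of highest order cancel. Therefore
\begin{equation}\label{prof}
\|f^\circ\|_{\cM^2}\le C\gamma^2,\qquad t\|(\partial_t-\Delta)f^\circ\|_{\cM^0}\le Ct_2^{1/2}.
\end{equation}

Introduce two parameters $\delta$ and $z$. In \eqref{sys}, replace $b$ by $zb$, and add
$\delta(1-z)(\partial_t-\Delta)f^\circ$ to the right-hand side of the equation for $f$. For
$z=1$ the system is unchanged. We look for
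\begin{equation}\label{expansion}
(\Psi-\id,f,m)=\sum_{\alpha=(k,j)\ne(0,0)}\delta^kz^j\,(\Psi_\alpha,f_\alpha,m_\alpha),
\end{equation}
and use the subscript $\alpha$ for the Taylor coefficients of all other quantities. Set
\[
|\alpha|=k+j,\qquad \Lambda_\alpha=\eps^2k+\eps Nj .
\]
We put $f_{(1,0)}=f^\circ$. Apart from this, we define $f_\alpha$ and then $m_\alpha$ by
applying $\mathcal S_{\Lambda_\alpha}$ to the coefficients of order $\alpha$ of the
right-hand sides. Finally $\Psi_\alpha=\mathcal I_{\Lambda_\alpha}v_\alpha$. This is a
recursion on $|\alpha|$: the only terms linear in the unknowns are those with $f$ in
$\mathcal R_1$ and those with $f,m$ in $v$. The identities \eqref{tang}--\eqref{jac} hold
for the truncated series with $\delta,z$ small, and hence coefficient by coefficient.

The system depends on $f$ and $e_3$ only through the vector $fe_3$, and in terms of this
vector it commutes with all rotations. So do $\mathcal S_\Lambda$ and
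$\mathcal I_\Lambda$. A coefficient of order $(k,j)$ is homogeneous of degree $k$ in
$f^\circ e_3$ and of degree $j$ in $b$, and $f^\circ$ is radial. Under rotations about any
axis its components are therefore trigonometric polynomials of degree at most $k+Nj+C$.
About the axis $e_3$ the degree is at most $Nj+C$, and at most $Nj$ for the scalar $Jf$.
Bernstein's inequality gives, in each of our norms and for each such coefficient,
\begin{equation}\label{bern}
\|\Omega h_\alpha\|\le C\eps^{-2}\Lambda_\alpha\|h_\alpha\|,\quad
\|\Omega_3h_\alpha\|\le C(1+Nj)\|h_\alpha\|,\quad
\eps\|\Omega_3(Jf)_\alpha\|\le\Lambda_\alpha\|(Jf)_\alpha\| .
\end{equation}

\subsection{Estimation of the coefficients}

Let $\eta=t_2^{1/20}$ and
\[
a_\alpha(t)=\gamma|\alpha|^{-5}\mu_\alpha E_{\Lambda_\alpha}(t),\qquad
\mu_{(k,0)}=1,\qquad \mu_{(k,j)}=2^{k+j}\eta^{j+1}\quad(j\ge1).
\]

\begin{proposition}\label{coeff}
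There is $\gamma>0$, independent of $b$, such that for all $L$ large enough depending on
$b$, all $\alpha$ and all $t\in[t_0,t_2]$,
\begin{equation}\label{ind}
\|G_\alpha\|_\cX+\|f_\alpha\|_{\cM^2}\le a_\alpha,\qquad
\|m_\alpha\|_{\cM^2}+\|\Omega m_\alpha\|_{\cM^2}+\|\Gamma_\alpha\|_\cX\le\Lambda_\alpha a_\alpha .
\end{equation}
\end{proposition}

\begin{proof}
Assume \eqref{ind} for all orders of length less than $|\alpha|$. Write $\alpha=(k,j)$,
$\Lambda=\Lambda_\alpha$ and $\Lambda_*=\eps+\Lambda$. Note that $\eps^2\le\Lambda$, and that
$\eps\le\Lambda$ if $j\ge1$.

\emph{Step 1: a rule for products.}
Use \eqref{Qx}, \eqref{tang} and \eqref{divcurl}, and expand every function of $F$ in
powers of $G$. Then $\Gamma$, $t\mathcal T$, $t\mathcal V$ and $t\mathcal R_1$ become sums
over $q$ of $q$-linear expressions in $G,f,m,\Gamma$ and their $\Omega$-derivatives. By
Lemma~\ref{spaces} they take values in $\cX$, $\cM^2$, $\cM^0$ and $\cM^0$ respectively,
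and for each $q$ their norms add up to at most $C^q$. For instance, every term of
$\mathcal T$ has two factors among $f,m,\Gamma/t$. One of them is $f$ or $m$ and is kept in
$\cM^2$; the other, multiplied by $t$, is placed in $\cX$.

The same holds after $\Omega$ is applied to the terms of the equation for $m$ by Leibniz'
rule, because $\Omega$ commutes with $\nabla$ and $Q$ up to terms of the same form without
$\Omega$. No factor then carries more than two $\Omega$-derivatives, and $\Gamma$ carries at
most one.

Consider $q\ge2$ factors, of orders $\alpha_1+\dots+\alpha_q=\alpha$. Select a
\emph{leading factor}: one with the largest $|\alpha_i|$ among those with $j_i\ge1$, or
among all of them if $j=0$. For another factor, of order $\beta=(k',j')$, put
\[
\tilde a_\beta=|\beta|^2a_\beta\quad\text{if }j'=0,\qquad
\tilde a_\beta=\eps^{-4}|\beta|^2a_\beta\quad\text{if }j'\ge1 .
\]
By \eqref{bern}, \eqref{ind} and $\eps N\le1$, this factor, with its $\Omega$-derivatives,
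is bounded by $C\tilde a_\beta$ if it is $G$ or $f$, and by $C\eps^2\tilde a_\beta$ if it is
$m$ or $\Gamma$. We claim that
\begin{equation}\label{conv}
\sum_{\alpha_1+\dots+\alpha_q=\alpha}a_{\mathrm{lead}}\prod_{\mathrm{others}}\tilde a_{\alpha_i}
\le(C\gamma)^{q-1}a_\alpha .
\end{equation}
The factors $E$ are handled by \eqref{E}. If $j=0$, we use
$|\alpha|\le q|\alpha_{\mathrm{lead}}|$ and $\sum_{k'}(k')^{-3}<\infty$. If $j\ge1$, the
quotient $\prod\mu_{\alpha_i}/\mu_\alpha$ provides $2^{-k_i}$ for each factor with $j_i=0$,
and $\eta$ for each non-leading factor with $j_i\ge1$. We conclude by
\[
|\alpha|\le q|\alpha_{\mathrm{lead}}|\prod_{j_i=0}(1+k_i),\qquad \eta\eps^{-4}\le1,\qquad
\sum_\beta|\beta|^{-3}<\infty .
\]

Define the \emph{cost} of a product as its explicit power of $\eps$, multiplied by the
following numbers.
\begin{itemize}
\item A non-leading $G$ or $f$ counts $1$, and a non-leading $m$ or $\Gamma$ counts
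$\eps^2$, whatever their $\Omega$-derivatives.
\item A leading $G$ or $f$ counts $1$, and a leading $m$, $\Omega m$ or $\Gamma$ counts
$\Lambda$.
\item Each further derivative of the leading factor counts $\eps^{-2}\Lambda$ if it is
$\Omega$, and $\eps^{-1}\Lambda_*$ if it is $Z\cdot\nabla$. Both numbers are at least $1$.
\end{itemize}
We sum \eqref{conv} over $q\ge2$, with $\gamma$ small. This shows that products of cost at
most $\kappa$ contribute at most $C\gamma\kappa a_\alpha$ at order $\alpha$.

\emph{Step 2: the coefficient $f_\alpha$.}
The term $\mathcal T^f=-\eps fZ\cdot\nabla f-A\cdot\Omega f$ has cost
$\Lambda_*\le1+\Lambda$, and $\mathcal V^f$ has cost $1$. The profile and its residual, at
orders $(1,0)$ and $(1,1)$, are covered by \eqref{prof}. Lemma~\ref{heat} gives
\begin{equation}\label{festimate}
\|f_\alpha\|_{\cM^2}\le C\gamma a_\alpha .
\end{equation}

\emph{Step 3: the coefficients $m_\alpha$ and $\Omega m_\alpha$.}
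The table bounds the costs of the terms of $\mathcal T^m$, and of their first
$\Omega$-derivatives, according to the leading factor.
\[
\begin{array}{l|cccc}
&G&f&m&\Gamma\\ \hline
\eps f\,\Gamma Z/t&-&\eps\Lambda&-&\Lambda_*\Lambda\\
\eps^2f^2\,Z\cdot\nabla\tilde Z&\Lambda_*^2&\Lambda&-&-\\
\eps f\,(A\cdot\Omega)\tilde Z&\Lambda_*\Lambda&\eps\Lambda&\eps\Lambda&-\\
\eps f\,Z\cdot\nabla\mt&\Lambda_*\Lambda&\eps\Lambda&\Lambda_*\Lambda&-\\
(A\cdot\Omega)\mt&\Lambda^2&-&\Lambda^2&-\\
\mt\cdot\nabla_xv,\ \ (D_xv)^T(m-\mt)&\eps^2\Lambda&-&\eps^2\Lambda&\Lambda^2
\end{array}
\]
The first three rows use \eqref{jac}. It shows that $\Omega(\Gamma Z)$, $\Omega\tilde Z$ and
$\Omega(Z\cdot\nabla\tilde Z)$ involve no derivatives of $\Gamma$ and $G$ other than
$Z\cdot\nabla$, taken at most once, once and twice respectively. All entries are at most
$C\Lambda(1+\Lambda)$.

We show next that the other terms, multiplied by $t$, and their first
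$\Omega$-derivatives, are bounded in $\cM^0$ by $C\gamma\Lambda a_\alpha$. The term
$\mathcal V^m$ has cost $\Lambda$, whether $m$ or $G$ is leading.

In $\mathcal R_1$ we substitute $D\tilde Z=(Z\cdot\nabla)G+F\,DZ$. Each product then
contains at most one derivative that is not along spheres, so Lemma~\ref{spaces}(ii)
leaves a factor $t^{1/2}$. The cost is $t_2^{1/2}\eps^{-1}\Lambda$, unless $j\ge1$ and the
leading factor is the $G$ contained in $\tilde Z$. (If $j=0$, then $Z\cdot\nabla$ only costs
a constant, by \eqref{bern}.) In the exceptional case we do not substitute. We bound
$\tilde Z$ and $\Omega\tilde Z$ in $\cX$ by \eqref{jac}, and spend the whole factor $t$ on
the two derivatives. The cost is then $\Lambda_*\le2\Lambda$. The linear part of
$\mathcal R_1$ contributes $Ct_2^{1/2}\eps^{-1}\Lambda a_\alpha$, by \eqref{festimate}.

In $\mathcal R_2$ we have $\curl_xp=J^{-1}F\curl b$, so each product contains at most one
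derivative of an unknown, which costs $t^{-1/2}$. Placing $\mo$ in $\cX$ costs $t^{-1/4}$.
The terms $U\times\curl_xp$ and $\curl_x\curl_xp$ have no factor in $\cM^2$, but they are
supported in $\operatorname{supp}b$, where $\rho\ge c_bt_2^{1/4}$. The first of them has
no derivative of an unknown, and the second has no factor $\mo$. Altogether, the $q$-linear
parts of $t\mathcal R_2$ have norm at most $C_bC^qt_2^{1/4}$. We count $b$, which occurs at
most twice, as a factor of order $(0,1)$ and of size $C_b\eta^{-2}a_{(0,1)}$; here $C_b$ may
also depend on $\gamma$. The contribution is at most
$C_bt_2^{1/4}\eta^{-4}\eps^{-2}\Lambda a_\alpha$, and
$t_2^{1/4}\eta^{-4}\eps^{-2}=Lt_2^{1/20}\to0$.

Since $\Omega$ commutes with $\mathcal S_\Lambda$, Lemma~\ref{heat} now gives
\begin{equation}\label{mestimate}
\|m_\alpha\|_{\cM^2}+\|\Omega m_\alpha\|_{\cM^2}\le C\gamma\Lambda a_\alpha .
\end{equation}

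\emph{Step 4: the coefficients $\Gamma_\alpha$ and $G_\alpha$.}
In \eqref{divcurl}, the terms $\Omega\cdot(JA)$ and $\Omega\sigma$ have cost $\Lambda$, whether
$m$ or $G$ is leading. So does $\eps\Omega_3(Jf)$, by the last inequality in \eqref{bern}.
The linear terms are bounded by \eqref{festimate} and \eqref{mestimate}. Thus
$\|\Gamma_\alpha\|_\cX\le C\gamma\Lambda a_\alpha$, and $\|G_\alpha\|_\cX\le C\gamma a_\alpha$ by
Lemma~\ref{heat}(ii).

The constants $C$ do not depend on $\alpha$ or $b$, and the conditions on $L$ do not
depend on $\alpha$. A small enough $\gamma$ closes the induction.
\end{proof}

\section{The initial and final states -- Proof of Theorem~\ref{engine}}\label{ends}

It remains to sum the series and to let $L\to\infty$, with $b$ and a small $\delta>0$ fixed.
The smallness required of $\delta$ does not depend on $b$.

\subsection{Convergence and the final state}

By \eqref{E}, for large $L$,
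\begin{equation}\label{size}
a_{(k,j)}\le512^k\big(2\cdot256^{N\sqrt L}\,\eta\big)^j\le512^k\,t_2^{j/25}.
\end{equation}
The fields $\Psi_\alpha$ and $v_\alpha$ vanish at infinity, and functions in $\cX$ are
$O(\langle y\rangle^{-2})$. Hence $\|\Psi_\alpha\|_{C^1_b}\le Ca_\alpha$ and
$t\|v_\alpha\|_\infty\le C\Lambda_\alpha a_\alpha$.

For $\delta\le2^{-10}$ and $0\le z\le1$, the series \eqref{expansion} therefore converges
absolutely, even after multiplication of its terms by any power of $|\alpha|$. Moreover
$\sum\delta^k\|G_\alpha\|_\cX\le C\delta+o(1)$. For small $\delta$ this lies within the radius
of convergence of all the expansions in $G$, and $\Psi(t)$ is a diffeomorphism with
$\Psi(t)(B_3)\subset B_4$. So the sum at $z=1$ solves \eqref{sys}. By
Proposition~\ref{reform}, the field $u$ of \eqref{ansatz} is a strong solution of \eqref{NS}
on $[t_0,t_2]$.

By \eqref{w2}, $f(t_2)$ and $m(t_2)$ are $O(t_2^{1/8}\langle y\rangle^{-2})$. Only orders with
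$\Lambda_\alpha>6$ contribute to $\Psi(t_2)-\id$, and they have $j\ge1$ or $k>6L$. By
\eqref{size}, $\Psi(t_2)-\id\to0$ in $C^1_b$. Consequently
\begin{equation}\label{final}
u(t_2)\to Pb\quad\text{in }\cH .
\end{equation}

\subsection{The leading term of the displacement}

The coefficient $m_{(1,0)}$ comes from the linear part of $\mathcal R_1$. It has the form
$h(t,|y|)\,e_3\times y$ and is $O(t_2^{1/2})$ in $\cM^2$. Such fields are tangent to spheres and
divergence-free. Hence $v_{(1,0)}=0$, $\Psi_{(1,0)}=0$ and $f_{(2,0)}=0$.

At order $(2,0)$, all terms in the equation for $m$ contain $m_{(1,0)}$, except for the
centrifugal force
\[
\mathcal C=-\eps^2(f^\circ)^2Z\cdot\nabla Z=\eps^2(f^\circ)^2y_h,\qquad y_h=(y_1,y_2,0).
\]
Therefore $m_{(2,0)}=\mathcal S_{2\eps^2}\mathcal C+O(t_2^{1/2}/t)$, and the time integral of the
error tends to zero. The multiplier in \eqref{mixed} equals
$-\one_{\tau>t}+O(\tau|\xi|^2)$, and $\int_{t_0}^{t_2}\tau\|\mathcal C(\tau)\|_{L^1}d\tau\le C$. So, in
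the sense of distributions,
\[
\int_{t_0}^{t_2}m_{(2,0)}\,dt=-\int_{t_0}^{t_2}(\tau-t_0)\,\mathcal C(\tau)\,d\tau+o(1)
\ \longrightarrow\ -\frac{\gamma^4}8\chi_0^2\,y_h .
\]
To see the last limit, expand the square of \eqref{profile}. The oscillating terms have
bounded coefficients and frequencies at least $4^L$, and there are $O(L^2)$ of them, so they
tend to zero. The other terms give
\[
\frac1{2L}\sum_{2L<i\le3L}\int_{t_0}^{t_2}(\tau-t_0)\,16^ie^{-2\cdot4^i\tau}\,d\tau\to\frac18 .
\]

Outside $B_3$ we have $v_{(2,0)}=-Q(\chi m_{(2,0)})$, and
$\Psi_{(2,0)}(t_0)=-\int_{t_0}^{t_2}v_{(2,0)}\,dt$. Since $\chi_0$ is radial, orthogonality of
spherical harmonics gives, outside $B_3$,
\[
Q(\chi_0^2y_h)=\frac{c_0}{4\pi}\nabla(\partial_1^2+\partial_2^2)|y|^{-1}
=-\frac{c_0}{4\pi}\nabla\partial_3^2|y|^{-1},\qquad c_0=\int\chi_0^2y_1^2\,dy>0 .
\]
With $c_*=\gamma^4c_0/(32\pi)$, we conclude that
\begin{equation}\label{quad}
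\Psi_{(2,0)}(t_0)\to c_*\nabla\partial_3^2|y|^{-1}\quad\text{for }|y|\ge5,
\end{equation}
pointwise and together with its derivatives.

\subsection{The initial state}

Let $\Psi^0$ and $v^0$ be the sums at $z=0$. They do not depend on $b$. By \eqref{size},
$\Psi(t_0)-\Psi^0(t_0)\to0$ and $\Psi^0(t_2)-\id\to0$ in $C^1_b$.

By \eqref{divcurl}, $v^0$ is a harmonic function of $x$ outside $B_4$. Also
$\int_{t_0}^{t_2}\|v^0\|_\infty\,dt\le C\delta$, because
$\int_{t_0}^{t_2}\Lambda E_\Lambda\,dt/t\le\sup E_\Lambda$. Its backward flow
$\Psi^0(t_0)\circ\Psi^0(t_2)^{-1}$ thus has uniformly bounded first and second derivatives on
$\{|y|\ge5\}$. Along a subsequence of $L$ that depends only on $\delta$, it converges there in
$C^1_{\mathrm{loc}}$ to a map $\Xi$. So does $\Psi(t_0)$, for every $b$. From \eqref{size} and
\eqref{quad},
\[
\big\|\Xi-\id-c_*\delta^2\nabla\partial_3^2|y|^{-1}\big\|_{C^1_b(|y|\ge5)}\le C\delta^3 .
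\]
Let $\zeta$ be smooth, equal to $0$ near $\overline{B_5}$ and to $1$ outside $B_6$. Set
\[
s=c_*\delta^2,\qquad \Phi_s=\big(\id+\zeta\,(\Xi-\id)\big)^{-1}.
\]
For small $\delta$, the map $\Phi_s$ belongs to $\mathcal D$ and satisfies the estimate of
Theorem~\ref{engine}.

Consider \eqref{ansatz} at time $t_0$, in the variable $x$. The field $\eps f\tilde Z+\chi m$ is
bounded for each $L$ and supported in $B_4$. The field $\mo$ tends to zero in $L^2\cap L^4$ by
\eqref{w2}. The field $p$ equals $(\Psi(t_0)^{-1})^*b$. Its support stays bounded, and it
converges to $\Phi_s^*b$ uniformly outside $B_7$. Hence
\[
u(t_0)=\Phi_s^\sharp Pb+Pg_L+o(1)\quad\text{in }\cH,
\]
where $g_L\in L^4$ vanishes outside $B_7$. Since $t_2-t_0\to0$, \eqref{final} shows that
$\Phi_s^\sharp Pb\leadsto_{B_7}Pb$. These fields $Pb$ are dense in $\cH$, so $\Phi_s$ is realizable
from $B_7$. Theorem~\ref{engine} is proved.\qed

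\section{Conclusion}\label{concl}

With the reductions of Section~\ref{prel}, the proof of Theorem~\ref{main} is complete. The
impulse is designed backwards in time. The last elementary displacement is fixed first, and
its initial state becomes the target of the preceding one, which is much faster. The initial
vorticity in $B_c$ thus contains the instructions for finitely many successive displacements.
They spread part of the fluid of $B_c$ over a fine lattice, and viscosity then merges the
lattice into the target.

The essential use of genericity is in Section~\ref{series}. The number of turns of the swirl
can only be bounded by $C\eps L=C\sqrt L$, which produces the factor $256^{N\sqrt L}$ in
\eqref{size}. This is harmless for a fixed angular degree $N$. It is not compensated by the
decay of the spherical harmonics of a general smooth, or even analytic, field. Treating every
$u_0$ would require control of these high azimuthal modes.

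\appendix

\section{Brackets of potential flows -- Proof of Lemma~\ref{brackets}}\label{appA}

For divergence-free fields, $[X,Y]=-\curl(X\times Y)$. Let $\mathcal W$ be the span of the
products $X\times Y$ with $X,Y\in\mathcal Y$. It is stable under differentiation. It contains
\[
V_i=\sum_{j,k,l}\epsilon_{ijk}\,\nabla\partial_j\partial_l|x|^{-1}\times\nabla\partial_k\partial_l|x|^{-1}
=2\sum_l(\operatorname{cof}T_l)\,e_i,\qquad T_l=\nabla^2\partial_l|x|^{-1},
\]
where $\epsilon_{ijk}$ is the alternating symbol. Since $T_l$ is symmetric and trace-free,
$\operatorname{cof}T_l=T_l^2-\frac12\operatorname{tr}(T_l^2)I$.

At $x=e_3$ the nonzero third derivatives of $|x|^{-1}$ are $\partial_3^3|x|^{-1}=-6$ and
$\partial_1^2\partial_3|x|^{-1}=\partial_2^2\partial_3|x|^{-1}=3$. So
$\sum T_l^2=\operatorname{diag}(18,18,54)$ and
$\sum\operatorname{cof}T_l=\operatorname{diag}(-27,-27,9)$. By homogeneity and rotation
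invariance,
\[
V_i=|x|^{-8}(-54e_i+72\hat x_i\hat x)=-45|x|^{-8}e_i-9\nabla(x_i|x|^{-8}).
\]
Thus $\curl\mathcal W$ contains $\curl(e_i\,\partial^\beta|x|^{-8})$ for all $i$ and $\beta$.

Let $H$ be a homogeneous harmonic polynomial of degree $d$. Then
$H(\partial)[\phi(|x|^2)]=2^dH(x)\phi^{(d)}(|x|^2)$. Also
$\Delta|x|^{-2n}=2n(2n-1)|x|^{-2n-2}$. With $x^*=x/|x|^2$, it follows that
$H(\partial)\Delta^k|x|^{-8}$ is a nonzero multiple of $|x|^{-8}H(x^*)|x^*|^{2k}$. Hence the
derivatives of $|x|^{-8}$ span all functions $|x|^{-8}R(x^*)$ with $R$ a polynomial.

The field $|x|^8A(x)$ is a smooth function of $x^*$ on the closed ball $|x^*|\le1/r$, since it
vanishes near $x^*=0$. We approximate it by polynomials in $C^2$. The map $x\mapsto x^*$ has
bounded derivatives on $\{|x|\ge r\}$, so the lemma follows.\qed

\section{The pressure estimate -- Proof of Lemma~\ref{spaces}(iv)}\label{appB}

This is a partial Schauder estimate in the spirit of \cite{DK}, with spheres in place of
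hyperplanes. Let $T=\partial_i\partial_j\Delta^{-1}$, with kernel $K$ off the origin. We first
prove that $\|Th\|_*\le C\|h\|_*$ for $h\in\cX$.

\emph{Radial functions.} If $g$ is radial and $\bar g(r)=r^{-3}\int_0^rs^2g(s)\,ds$, then
\begin{equation}\label{radial}
Tg=(g-3\bar g)\,\hat y_i\hat y_j+\bar g\,\delta_{ij}.
\end{equation}
Thus $\|Tg\|_\infty\le C\|g\|_\infty$. Cotlar's inequality bounds the truncated singular integrals
by the maximal functions of $g$ and $Tg$. For compactly supported $g$ it gives
\begin{equation}\label{cotlar}
\sup_{y,\,d>0}\Big|\int_{|z-y|>d}K(y-z)g(z)\,dz\Big|\le C\|g\|_\infty .
\end{equation}

\emph{One annulus.} Let $h$ be supported in $\{\frac12\le|y|\le2\}$, with $|h|\le1$ and
$|h(r\theta)-h(r\theta')|\le|\theta-\theta'|^{1/2}$ for unit vectors $\theta,\theta'$. Put
$h_\theta(z)=h(|z|\theta)$, a radial function. For $\frac14\le|y|\le4$,
\[
Th(y)=Th_{\hat y}(y)+\int K(y-z)(h-h_{\hat y})(z)\,dz,\qquad |(h-h_{\hat y})(z)|\le C|z-y|^{1/2}.
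\]
So $|Th(y)|\le C$. Now let $|y'|=|y|$, $d=|y-y'|$ and $g=h_{\hat y}-h_{\hat y'}$, so that
$|g|\le Cd^{1/2}$. We compare the formulas at $y$ and $y'$. The first terms differ by
$O(d^{1/2})$, by \eqref{radial}. Each integral over $\{|z-y|\le2d\}$ is $O(d^{1/2})$. What remains
is
\[
\int_{|z-y|>2d}\big(K(y-z)-K(y'-z)\big)(h-h_{\hat y'})\,dz-\int_{|z-y|>2d}K(y-z)\,g\,dz .
\]
This is $O(d^{1/2})$, by $|\nabla K(z)|\le C|z|^{-4}$ and \eqref{cotlar}.

\emph{Summation.} Let $\phi$ be a radial cutoff equal to $1$ near $0$. By a dyadic radial
partition of unity, $h=h(0)\phi+\sum_{k\in\mathbb Z}h_k$, where $h_k(2^k\cdot)$ is
$C\varpi(2^k)\|h\|_*$ times a function as above. Clearly $\|T\phi\|_*\le C$. Normalize $\|h\|_*=1$.
The previous step controls $Th_k$ for $2^{k-2}\le|y|\le2^{k+2}$. Elsewhere,
\begin{align*}
|Th_k|+|y|\,|\nabla Th_k|&\le C\varpi(2^k)(2^k/|y|)^3&&\text{for }|y|\ge2^{k+2},\\
|Th_k|+2^k|\nabla Th_k|&\le C\varpi(2^k)&&\text{for }|y|\le2^{k-2}.
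\end{align*}
The exponents of $\varpi$ satisfy $0<\frac12<1$ and $-3<-2<0$. Summing geometric series therefore
bounds the three terms of $\|Th\|_*$.

\emph{Derivatives.} The bound on $\|Qh\|_*$ controls $Qh$ and $|R-I|^{-1/2}((Qh)\circ R-Qh)$ in
$L^\infty$. The operator $Q$ is bounded for the seminorm $[\nabla^2h]_{C^{1/2}(\R^3)}$, and it
commutes with $h\mapsto R^{-1}h\circ R$. This controls the top-order seminorms in
$\|Qh\|_{2,t,1}$, and the intermediate ones follow by interpolation.\qed

\end{document}
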